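\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[top=1.4in, bottom=1.4in, right=1.2in, left=1.2in]{geometry}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Pj}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\osc}{osc}

\title[Motion of Julia sets through bifurcations]{Measurable motion of Julia sets through bifurcations of endomorphisms of $\Pj^k$}
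\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Measurable holomorphic motions of Julia sets are known to exist in stable families of endomorphisms of $\Pj^k$. We extend them to arbitrary families. A unique measurable motion exists over every simply connected real parameter manifold near which the bifurcation current has small enough mass. This covers stable families, and almost every segment issued from any parameter of any family.
\end{abstract}

\maketitle

{\small\noindent\emph{Key Words}: holomorphic dynamics, bifurcation current, equilibrium measure, measurable motion.}

\section{Introduction and results}

By the theorem of Ma\~n\'e-Sad-Sullivan \cite{MSS} and Lyubich \cite{Ly}, the Julia sets of a family of rational maps move holomorphically exactly where the repelling cycles do. Berteloot and Bianchi \cite{BeBi} found a counterpart on $\Pj^k$: in a stable family, almost every point of the Julia set can be followed, without collisions. We show here that this measurable motion does not stop at the bifurcation locus.

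Let $M$ be a connected complex manifold of dimension $m$ and let $f(\la,z)=(\la,f_\la(z))$ be a holomorphic family of endomorphisms of $\Pj^k$ of degree $d\ge2$, parametrized by $M$. We denote by $\mu_\la$ the measure of maximal entropy of $f_\la$, by $J_\la$ its support, and by $L(\la)$ the sum of its Lyapunov exponents. The function $L$ is plurisubharmonic. The current $dd^cL$ is the \emph{bifurcation current}, its support is the \emph{bifurcation locus}, and $f$ is \emph{stable} when $dd^cL=0$.

The main theorem of \cite{BeBi}, later included in the article \cite{BBD} with Dupont, assumes that $M$ is simply connected and that the repelling cycles contained in $J_\la$ move holomorphically. It provides a measurable holomorphic motion of the $J_\la$ and a unique structural web. The assumption on cycles is equivalent to stability, by \cite{BBD} and Berteloot-Buff \cite{BeBu}. Bianchi-Ji-Xie \cite{BJX} proved that it follows from the existence of a compactly supported web of holomorphic graphs. Bianchi-Rakhimov \cite{BR} extended the motion to all ergodic measures of entropy larger than $(k-1)\ln d$. All these motions live in the stability locus, which for $k\ge2$ is not even dense \cite{BT,Du}.

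To leave the stability locus we allow real parameters. Let $Q$ be a connected smooth manifold of real dimension $q\ge1$, possibly with boundary, and let $\phi:Q\to M$ be locally Lipschitz. The two main examples are the identity of $M$ and a path $[0,1]\to M$. For $t\in Q$ we write $f_t,\mu_t,J_t$ for $f_{\phi(t)},\mu_{\phi(t)},J_{\phi(t)}$. Let $\cC(Q)$ be the space of continuous maps $\gamma:Q\to\Pj^k$, with the topology of local uniform convergence. We set
\[
p_t(\gamma):=\gamma(t),\qquad \cF(\gamma)(t):=f_t(\gamma(t)).
\]
The next two notions are those of \cite{BeBi}, with continuous graphs in place of holomorphic ones.

\begin{defn}
A \emph{structural web over} $Q$ is an $\cF$-invariant Borel probability measure $\cM$ on $\cC(Q)$ such that $p_{t\star}\cM=\mu_t$ for all $t\in Q$. Its support need not be compact.
\end{defn}

\begin{defn}
A \emph{measurable motion of the Julia sets over} $Q$ is a Borel set $\cL\subset\cC(Q)$ with $\cF(\cL)=\cL$ such that, for every $t\in Q$:
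\begin{itemize}
\item[1)] $p_t$ is injective on $\cL$,
\item[2)] $p_t(\cL)$ avoids the grand orbit of the critical set of $f_t$,
\item[3)] $p_t(\cL)\subset J_t$ and $\mu_t(p_t(\cL))=1$,
\item[4)] each element of $\cL$ has $d^k$ preimages in $\cL$ under $\cF$.
\end{itemize}
Its \emph{holonomies} are the conjugacies $h_{t,t'}:=p_{t'}\circ(p_t|_{\cL})^{-1}$.
\end{defn}

We replace stability by a condition on the mass of $dd^cL$ near $\phi(Q)$. In a chart of $M$, with Euclidean K\"ahler form $\beta$, consider the Lelong ratio
\[
\Theta(\la,r):=r^{2-2m}\int_{B(\la,r)}dd^cL\wedge\beta^{m-1}.
\]

\begin{defn}
The map $\phi$ is \emph{tame} if each point of $Q$ has a neighbourhood $U$ such that, for some $a>2q+1$,
\begin{equation}\label{tame}
\int_U\Theta(\phi(t),r)\,dt=O\big(r^q\,|\ln r|^{-a}\big)\qquad\text{as } r\to0.
\end{equation}
\end{defn}

This does not depend on the charts, since a change of chart replaces $\Theta(\la,r)$ by at most $C\Theta(\la,Cr)$. When $m=1$, a smooth embedded compact arc is tame as soon as its $r$-neighbourhood has bifurcation measure $O(|\ln r|^{-4})$.

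The velocity of the motion will be given by the series which is familiar from hyperbolic dynamics,
\begin{equation}\label{xi}
\xi(\la,z):=-\sum_{j\ge1}(D_zf_\la^j)^{-1}\circ(\partial_\la f_\la)\big(f_\la^{j-1}(z)\big).
\end{equation}
Where it converges, this is a $\C$-linear map $T_\la M\to T_z\Pj^k$. We can now state our main theorem.

\begin{thm}\label{Main}
Let $f:M\times\Pj^k\to M\times\Pj^k$ be any holomorphic family of endomorphisms of degree $d\ge2$. Let $Q$ be simply connected and $\phi:Q\to M$ be tame. Then there exist a measurable motion $\cL$ of the Julia sets over $Q$ and a unique structural web $\cM$ over $Q$. Every measurable motion over $Q$ has full $\cM$-measure. Moreover:
\begin{itemize}
\item[1)] Every $\gamma\in\cL$ is locally Lipschitz, the series \eqref{xi} converges locally uniformly along $\gamma$, and $D\gamma=\xi(\phi,\gamma)\circ D\phi$ almost everywhere. If $\phi$ is $C^\infty$, or holomorphic, then so is $\gamma$.
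\item[2)] $\cM$ is the only $\cF$-invariant probability measure on $\cC(Q)$ whose image under $p_t$ is $\mu_t$ for at least one $t$.
\item[3)] For all $t,t'\in Q$ there is $\alpha>0$ such that $h_{t,t'}$ is $\alpha$-H\"older on sets of $\mu_t$-measure arbitrarily close to $1$.
\end{itemize}
\end{thm}

For a stable family $\Theta$ vanishes, and the choice $\phi=\mathrm{id}_M$ gives back the theorem of \cite{BeBi}. Tame paths, on the other hand, abound in every family. They may lie entirely in the bifurcation locus when this locus has interior.

\begin{thm}\label{Paths}
Let $f$ be any holomorphic family, $B$ a ball which is relatively compact in a chart of $M$, and $\la_0$ any point of $B$. The segment $[\la_0,\la]$ is tame for Lebesgue-almost every $\la\in B$. When $m=1$, it is tame whenever $\arg(\la-\la_0)$ lies outside a set of Hausdorff dimension zero. In particular, any two parameters of $M$ are joined by a path over which the Julia sets have a measurable motion.
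\end{thm}

To our knowledge these results are new even for $k=1$. Applied to the connected family of all endomorphisms of degree $d$, they show that any two of these, with their measures of maximal entropy, are conjugate by an isomorphism which is bi-H\"older on sets of almost full measure. Taking a power map as one of the two, one recovers the Bernoulli property, due to Heicklen-Hoffman \cite{HH} for $k=1$ and to Briend \cite{Br} in general. The isomorphism depends on the path, as is already the case outside the Mandelbrot set \cite{BDK}.

Combined with \cite{BJX}, our results also show that holomorphy can be dropped from the characterization of stability by webs.

\begin{thm}\label{Equiv}
If $M$ is simply connected, the following properties are equivalent:
\begin{itemize}
\item[(A)] the repelling cycles contained in $J_\la$ move holomorphically over $M$,
\item[(B)] $dd^cL=0$ on $M$,
\item[(C)] there is an $\cF$-invariant probability measure $\cN$ on the space $\cC(M)$ of continuous maps such that $p_{\la_0\star}\cN=\mu_{\la_0}$ for one parameter $\la_0$.
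\end{itemize}
\end{thm}

It follows that the logarithmic factor in \eqref{tame} cannot be deleted. Indeed, if $M$ is a disc and $\phi=\mathrm{id}_M$, then $q=2$ and the left-hand side of \eqref{tame} is $O(r^2)$ for every family, whereas a web exists only for stable ones. We do not know whether $o(r^q)$ would suffice, and we do not prove that any condition is necessary when $q=1$.

The proof follows the preimages under $f_\la^n$ of a random point as $\la$ varies. In the presence of bifurcations they are multivalued, and the normality arguments of the stable case are not available. We show instead that the probability that such a preimage moves faster than $1/r$ is controlled, up to logarithms, by the bifurcation current at scale $r$ (Proposition \ref{PropSpeed}). A Sobolev inequality turns this into a local web whose graphs keep away from the critical set (Theorem \ref{ThmWeb}). Building a flow as a measure on curves is an idea from the theory of transport equations \cite{Am}. We then pass from the web to the motion by contracting inverse branches along graphs. This last strategy is the one of \cite{BeBi}, and goes back to Briend-Duval \cite{BD1} for a single map.

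\section{From structural webs to measurable motions}

Let $\omega$ be the Fubini-Study form, with $\int\omega^k=1$. Distances and Jacobians refer to $\omega$, and linear maps carry the Hilbert-Schmidt norm. To define Sobolev and $C^s$ norms of maps into $\Pj^k$, we embed $\Pj^k$ isometrically in a Euclidean space. We set
\[
\psi(\la,z):=\ln|\Jac f_\la(z)|,\qquad \gamma_n:=\cF^n(\gamma).
\]
Locally uniformly in $\la$, we have $\|(Df_\la)^{-1}\|\le Ce^{-\psi}$. By the chain rule, the $n$-th partial sum of \eqref{xi} is
\[
\xi_n(\la,z)=-(D_zf^n_\la)^{-1}\circ\partial_\la (f_\la^n)(z).
\]

We use the following standard facts, for which we refer to \cite{DS}. The measure $\mu_\la$ is the limit of $d^{-kn}(f_\la^n)^\star\omega^k$ and satisfies $f_\la^\star\mu_\la=d^k\mu_\la$. It is mixing, gives no mass to hypersurfaces, and depends continuously on $\la$. The function $L$ is locally H\"older continuous \cite[Section 2.5]{DS}. The Lyapunov exponents of $\mu_\la$ are at least $\frac12\ln d$ \cite{BD1}.

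We shall often use the \emph{uniqueness of lifts}. Suppose that $\gamma,\gamma'$ are continuous on a connected set, that $\gamma_n=\gamma'_n$, and that $\gamma(t)$ is never critical for $f_t^n$. Then the set $\{\gamma=\gamma'\}$ is open and closed, so $\gamma$ and $\gamma'$ coincide as soon as they agree at one point.

\subsection{Local webs}

A \emph{cube} is a subset of $Q$ which some chart identifies with a closed cube of $\R^q$. The following result contains the main estimates of the paper and is proved in Section \ref{SecSpeed}.

\begin{thm}\label{ThmWeb}
Let $f$ be any holomorphic family.
\begin{itemize}
\item[1)] If $\phi$ is tame, every $t_0\in Q$ has a cube neighbourhood $U$ over which there is a structural web $\cM$ with two properties: $\cM$-almost every $\gamma$ belongs to $W^{1,1}(U)$, and the function $\Psi(\gamma):=\sup_{t\in U}|\psi(\phi(t),\gamma(t))|$ is $\cM$-integrable.
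\item[2)] For every $\la$ the series \eqref{xi} converges $\mu_\la$-almost everywhere, and $\la\mapsto\int\|\xi(\la,\cdot)\|\,d\mu_\la$ is locally integrable on $M$.
\end{itemize}
\end{thm}

\subsection{Inverse branches along the graphs}\label{SSInv}

In this subsection $\phi$ is tame and $t_0\in Q$ is fixed. Since the exponents of $\mu_{t_0}$ are positive, we may fix an integer $p\ge1$ such that
\begin{equation}\label{choicep}
\int\ln\|(Df_{t_0}^p)^{-1}\|\,d\mu_{t_0}<-2.
\end{equation}
We set $\cG:=\cF^p$. Given a cube $V$, a small $\rho>0$ and $\gamma\in\cC(V)$, we say that $n\ge1$ is a \emph{good time} for $\gamma$ if the following holds. For each $t\in V$, the map $f_t^{pn}$ has an inverse branch $g_t$ on $B(\gamma_{pn}(t),\rho)$ which sends the center to $\gamma(t)$ and whose values are at distance at most $\rho e^{-n}$ from $\gamma(t)$. Such a branch is unique. By Montel's theorem, $g_t(y)$ is continuous in $(t,y)$, and the set of $\gamma$ for which $n$ is a good time is closed.

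\begin{prop}\label{PropInv}
There exist a cube neighbourhood $V$ of $t_0$, a number $\rho>0$ and an ergodic $\cG$-invariant probability measure $\cM_V$ on $\cC(V)$, with $p_{t\star}\cM_V=\mu_t$ for all $t\in V$, such that for $\cM_V$-almost every $\gamma$:
\begin{itemize}
\item[1)] the good times of $\gamma$ have lower density larger than $9/10$,
\item[2)] $\gamma$ has on $V$ the properties listed in assertion 1) of Theorem \ref{Main}.
\end{itemize}
\end{prop}

\begin{proof}
Take $U$ and $\cM$ from Theorem \ref{ThmWeb} and decompose $\cM$ into $\cG$-ergodic components. As $\mu_t$ is ergodic for $f_t^p$, almost every component projects to $\mu_t$ for all $t$ in a countable dense set, hence for all $t$. We choose such a component $\cM'$ which is carried by $W^{1,1}$ and integrates $\Psi\circ\cF^i$ for $0\le i<p$. For a cube neighbourhood $V\subset U$ of $t_0$, set
\[
u(\gamma):=\sup_{t\in V}\ln\|(D_{\gamma(t)}f_t^p)^{-1}\|.
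\]
Then $-C\le u\le C+\sum_{i<p}\Psi\circ\cF^i$. By dominated convergence, $\int u\,d\cM'$ tends to the integral in \eqref{choicep} when $V$ shrinks to $t_0$. We fix $V$ such that $\int u\,d\cM'<-2$, and let $\cM_V$ be the image of $\cM'$ under restriction to $V$.

1) We use the quantitative inverse function theorem, as in \cite{BD1}. There is $c_p>0$ such that, if $u(\gamma)<\infty$ and $t\in V$, then $f_t^p$ has an inverse branch on $B(\gamma_p(t),c_pe^{-2u(\gamma)})$ which sends the center to $\gamma(t)$ and is $e^{v(\gamma)}$-Lipschitz, where $v:=u+\ln2$. Note that $\int v\,d\cM_V<-1$.

The natural extension of $(\cC(V),\cG,\cM_V)$ consists of sequences $\widehat\gamma=(\gamma^i)_{i\in\mathbb Z}$ with $\cG(\gamma^i)=\gamma^{i+1}$. On this space we define
\[
R(\widehat\gamma):=\inf_{i\ge1}\;c_p\exp\Big(-2u(\gamma^{-i})-\sum_{0<l<i}v(\gamma^{-l})\Big).
\]
By Birkhoff's theorem the terms of this infimum tend to $+\infty$, so $R>0$ almost everywhere. If $\rho\le R(\widehat\gamma)$, induction on $i$ shows that $B(\gamma^0(t),\rho)$ can be pulled back $i$ times along $\widehat\gamma$, with image in the ball of center $\gamma^{-i}(t)$ and radius $\rho\exp\sum_{0<l\le i}v(\gamma^{-l})$.

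Choose $\rho$ so small that $R\ge\rho$ with probability larger than $9/10$. For almost every $\widehat\gamma$, the integers $n$ for which the $n$-th shift of $\widehat\gamma$ satisfies $R\ge\rho$ have density larger than $9/10$. All but finitely many of them are good times for $\gamma^0$, because $\sum_{0\le l<n}v(\gamma^l)\le-n$ for large $n$.

2) Set $I_n(t):=(D_{\gamma_n(t)}f_t)^{-1}$. For almost every $\gamma$, the numbers $\sup_V|\psi(\phi,\gamma_n)|$ are finite and are $o(n)$. Split a product of consecutive $I_l$ into blocks of length $p$ starting at multiples of $p$, and at most $2p$ other factors. Birkhoff's theorem for $u$ then gives, for every $\eps>0$,
\begin{equation}\label{prod}
\sup_V\|I_nI_{n+1}\cdots I_{n+j-1}\|\le C_\eps(\gamma)\,e^{\eps n-j/p}\qquad(n\ge0,\ j\ge1).
\end{equation}
So \eqref{xi} converges uniformly along $\gamma$. Differentiating $\gamma_n(t)=f_t^n(\gamma(t))$, we get
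\[
D\gamma-\xi_n(\phi,\gamma)\circ D\phi=I_0\cdots I_{n-1}\,D\gamma_n .
\]
By Poincar\'e recurrence, $\|D\gamma_n\|_{L^1}$ is bounded along a subsequence. Hence $D\gamma=\xi(\phi,\gamma)\circ D\phi$ almost everywhere. In particular $\gamma$ is Lipschitz, and it is holomorphic if $\phi$ is.

Assume now that $\phi$ is $C^\infty$. The equation passes from $\gamma$ to $\gamma_n$, where it reads
\begin{equation}\label{ode}
D\gamma_n=-\sum_{j\ge1}I_n\cdots I_{n+j-1}\,(\partial_\la f_\la)(\gamma_{n+j-1})\,D\phi .
\end{equation}
We show by induction on $s$ that $\|\gamma_n\|_{C^s}\le e^{o(n)}$, the case $s=0$ being trivial. View $I_n$ as a matrix, vanishing on the normal space to $\Pj^k$. It is a smooth function of $(\phi,\gamma_n)$ divided by the smooth function $e^{2\psi}$, so the induction hypothesis gives $\|I_n\|_{C^s}\le e^{o(n)}$. A derivative of order at most $s$ of the $j$-th term of \eqref{ode} is a sum of at most $(j+2)^s$ products. Each product consists of at most $s+2$ factors bounded by $e^{o(n+j)}$ and of at most $s+1$ strings of undifferentiated $I_l$, of total length at least $j-s$. By \eqref{prod}, the $j$-th term has $C^s$ norm at most $C'_\eps e^{\eps n-j/2p}$ for every $\eps>0$. Summing over $j$ gives $\|\gamma_n\|_{C^{s+1}}\le e^{o(n)}$.
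\end{proof}

The next lemma takes the place of the $\la$-lemma. It does not use any analyticity in the parameter.

\begin{lem}\label{LemHolder}
Let $W\subset V$ be a cube and $\cK\subset\cC(W)$ be compact. There exist $\alpha>0$ and constants $C_N$ with the following property. Let $\gamma,\gamma'\in\cC(W)$. Assume that, for every $n\ge N$, the interval $[n/2,n]$ contains a good time $i$ for $\gamma$ such that $\cG^i\gamma$ and $\cG^i\gamma'$ belong to $\cK$. Then
\[
\sup_W\dist(\gamma,\gamma')\le C_N\big(\inf_W\dist(\gamma,\gamma')\big)^\alpha.
\]
\end{lem}

\begin{proof}
Let $\Lambda\ge e$ be a Lipschitz constant for the maps $f_t^p$, $t\in V$. Cut $W$ into finitely many cubes $W'$ on which the elements of $\cK$ oscillate by less than $\rho/3$.

Suppose that $\dist(\gamma(t),\gamma'(t))<\Lambda^{-n}\rho/3$ for some $t\in W'$ and $n\ge N$. Let $i$ be as in the statement and let $g_s$, $s\in W$, be the corresponding inverse branches. We have $\dist(\cG^i\gamma,\cG^i\gamma')<\rho$ on $W'$, so $\gamma''(s):=g_s(\cG^i\gamma'(s))$ is defined and continuous on $W'$. The map $g_t\circ f_t^{pi}$ is defined on $B(\gamma(t),\Lambda^{-n}\rho)$. It is the identity near the center, hence on the whole ball. Thus $\gamma''(t)=\gamma'(t)$, and $\gamma''=\gamma'$ on $W'$ by uniqueness of lifts. Therefore $\dist(\gamma,\gamma')\le\rho e^{-n/2}$ on $W'$.

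Taking $n$ as large as possible, we obtain the inequality on $W'$ with exponent $1/(2\ln\Lambda)$. It remains to apply it along chains of adjacent cubes $W'$.
\end{proof}

Fix a compact set $\cK\subset\cC(V)$ with $\cM_V(\cK)>9/10$. Let $\cA_{V,N}$ be the set of $\gamma\in\cC(V)$ such that, for every $n\ge N$, more than $4n/5$ of the integers $i\in[1,n]$ are good times with $\cG^i\gamma\in\cK$. These Borel sets increase with $N$, and their union $\cA_V$ has full $\cM_V$-measure. Lemma \ref{LemHolder} applies to any two elements of $\cA_{V,N}$, since they share more than $3n/5$ such integers. In particular, \emph{distinct elements of $\cA_V$ have disjoint graphs}.

\begin{prop}\label{PropUniq}
Let $W\subset V$ be a cube and $\cN$ a $\cG$-invariant probability measure on $\cC(W)$ such that $p_{t\star}\cN=\mu_t$ for one $t\in W$. Then $\cN$ is the image of $\cM_V$ under restriction to $W$. In particular $\cM_V$ is a structural web.
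\end{prop}

\begin{proof}
Disintegrating both measures over $\mu_t$, we obtain a random pair $(\gamma,\gamma')$ such that $\gamma$ has law $\cM_V$, $\gamma'$ has law $\cN$, and $\gamma(t)=\gamma'(t)$. Let $\cK_l$ be an increasing sequence of compact sets with $\cN(\cK_l)\to1$. By Birkhoff's theorem, almost surely the $\cG$-orbit of $\gamma'$ visits some $\cK_l$ with frequency larger than $9/10$. Also $\gamma\in\cA_V$ almost surely. Lemma \ref{LemHolder}, applied with the compact set $\cK|_W\cup\cK_l$, gives $\gamma'=\gamma|_W$. For the last assertion, take $W=V$ and $\cN=\cF_\star\cM_V$.
\end{proof}

\subsection{Existence and uniqueness of the motion}

\begin{proof}[Proof of Theorem \ref{Main}]
Cover $Q$ by the relative interiors of countably many cubes $V$ given by Subsection \ref{SSInv}. For $t\in V$ the map $p_t$ is injective on $\cA_V$, so it is an isomorphism from $(\cC(V),\cF,\cM_V)$ to $(\Pj^k,f_t,\mu_t)$. We obtain isomorphisms $h^V_{t,t'}:=p_{t'}\circ p_t^{-1}$, which we consider modulo null sets. By Proposition \ref{PropUniq}, $h^V_{t,t'}=h^{V'}_{t,t'}$ whenever $t$ and $t'$ lie in a cube contained in $V\cap V'$. Composing these isomorphisms along a path therefore gives a result which only depends on the homotopy class of the path. As $Q$ is simply connected, we get isomorphisms $h_{t,t'}$ for all $t,t'\in Q$. They satisfy $h_{t',t''}\circ h_{t,t'}=h_{t,t''}$, and they agree with $h^V_{t,t'}$ in the interior of $V$.

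Fix $t_0\in Q$ and an interior point $t_V$ of each $V$. For $\mu_{t_0}$-almost every $z$, let $\gamma_z^V$ be the element of $\cA_V$ whose value at $t_V$ is $h_{t_0,t_V}(z)$. For each interior point $t$ of $V$ we have $\gamma_z^V(t)=h_{t_0,t}(z)$ for almost every $z$. Using a countable dense set of points $t$, we see that for almost every $z$ the maps $\gamma_z^V$ glue to some $\gamma_z\in\cC(Q)$, and that $\cF(\gamma_z)=\gamma_{f_{t_0}(z)}$. The law $\cM$ of $\gamma_z$ is a structural web over $Q$, and it restricts to $\cM_V$ on each $V$.

Let $\cN$ be an invariant probability measure with $p_{t\star}\cN=\mu_t$ for one $t$. Applying Proposition \ref{PropUniq} along chains of cubes, we find that $\cN$ restricts to $\cM_V$ on each $V$. Hence, for every $t'$, we have $\gamma(t')=h_{t_0,t'}(\gamma(t_0))$ for $\cN$-almost every $\gamma$. So $\cN=\cM$, which proves 2) and the uniqueness of the web. If $\cL'$ is any measurable motion, the image of $\mu_{t_0}$ under $(p_{t_0}|_{\cL'})^{-1}$ is such a measure $\cN$. Thus $\cM(\cL')=1$.

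We now construct $\cL$. Take a Borel set of full measure in $\supp\cM$ whose elements, once restricted to any $V$, belong to $\cA_V$ and satisfy assertion 2) of Proposition \ref{PropInv}. Intersecting it with its preimages under all $\cF^n$, we get such a set $\cL_0$ with $\cF(\cL_0)\subset\cL_0$. Since $Q$ is connected, every $p_t$ is injective on $\cL_0$. Moreover $p_t(\cL_0)\subset\supp\mu_t=J_t$. Let $E$ be the grand orbit under $f_{t_0}$ of the union of $\Pj^k\setminus p_{t_0}(\cL_0)$ and of the critical set. It is a Borel set of zero $\mu_{t_0}$-measure. We set
\[
\cL:=\{\gamma\in\cL_0\;\colon\;\gamma(t_0)\notin E\}.
\]
Then $\cM(\cL)=1$ and $\cF(\cL)\subset\cL$.

If $\gamma\in\cL$, the point $\gamma(t_0)$ has $d^k$ distinct preimages, and each of them is the value at $t_0$ of some $\gamma'\in\cL$. As $\cF(\gamma')$ and $\gamma$ agree at $t_0$, they are equal. So $\gamma$ has exactly $d^k$ preimages in $\cL$. Their values at any $t$ are distinct, hence form the whole fiber $f_t^{-1}(\gamma(t))$. It follows that $p_t(\cL)$ is completely invariant and contains no critical point. Thus $\cL$ is a measurable motion, and it satisfies 1).

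For 3), join $t$ to $t'$ by a finite chain of cubes $V$. Consider the elements of $\cL$ whose restrictions to these cubes lie in $\cA_{V,N}$. Their measure tends to $1$ as $N\to\infty$. By Lemma \ref{LemHolder}, $h_{t,t'}$ is H\"older on their image under $p_t$, with an exponent independent of $N$.
\end{proof}

\subsection{Tame paths and continuous webs}

\begin{proof}[Proof of Theorem \ref{Paths}]
Let $\tau$ be the restriction of $dd^cL\wedge\beta^{m-1}$ to a compact neighbourhood of $\overline B$ in the chart. As $L$ is H\"older, there is $\kappa\in\,]0,1[$ such that $\tau(B(\la,s))\le Cs^{2m-2+\kappa}$ for all $\la$ and $s$. Put $\phi_\la(t):=\la_0+t(\la-\la_0)$. For $r\le t\le1$, a change of variables and Fubini's theorem give
\[
\int_B\Theta(\phi_\la(t),r)\,d\la\le Ct^{-2m}r^2\,\tau(B(\la_0,Ct))\le Cr^2t^{\kappa-2}.
\]
For $t\le r$ we use $\Theta\le Cr^\kappa$. Altogether $\int_B\int_0^1\Theta(\phi_\la(t),r)\,dt\,d\la\le Cr^{1+\kappa}$. Hence the series
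\[
\sum_i2^{i(1+\kappa/2)}\int_0^1\Theta(\phi_\la(t),2^{-i})\,dt,
\]
taken over large $i$, converges for almost every $\la$. Since $\Theta$ increases with $r$, the path $\phi_\la$ is then tame. Any two points of $B$ are thus joined to a common third point by tame segments. A concatenation of tame paths is tame, so any two points of $M$ are joined by a tame path.

Let now $m=1$, and let $\tau'$ be the image of $\tau$ under $\arg(\cdot-\la_0)$. Let $\vartheta:=\arg(\la-\la_0)$. Outside $B(\la_0,\sqrt r)$, the $r$-neighbourhood of $[\la_0,\la]$ lies in a sector of opening $4\sqrt r$. Therefore
\[
\int_0^1\Theta(\phi_\la(t),r)\,dt\le C_\la\, r\Big(r^{\kappa/2}+\tau'\big([\vartheta-2\sqrt r,\vartheta+2\sqrt r]\big)\Big).
\]
So $\phi_\la$ is tame, with $a=4$, unless $\tau'([\vartheta-s,\vartheta+s])>|\ln s|^{-4}$ for arbitrarily small $s$. Since $\tau'$ is finite, Vitali's covering lemma shows that these angles $\vartheta$ form a set of Hausdorff dimension zero.
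\end{proof}

\begin{proof}[Proof of Theorem \ref{Equiv}]
The equivalence of (A) and (B) is \cite[Theorem 4.1]{BeBu}, and (B) implies (C) by Theorem \ref{Main}. Assume (C). For every tame path $\phi$ issued from $\la_0$, the image of $\cN$ under $\gamma\mapsto\gamma\circ\phi$ is the structural web over this path, by assertion 2) of Theorem \ref{Main}. So $p_{\la\star}\cN=\mu_\la$ for all $\la$, by Theorem \ref{Paths}.

Let $U$ be a cube in a holomorphic chart of $M$ and let $e$ be one of its $2m$ real coordinate directions. We have $\int_U\Theta(\la,r)\,d\la=O(r^2)$. As in the previous proof, it follows that almost every maximal segment of $U$ parallel to $e$ is tame. On each tame segment, $\cN$-almost every $\gamma$ is Lipschitz with derivative $\xi(\la,\gamma(\la))e$. By assertion 2) of Theorem \ref{ThmWeb}, the function $\|\xi(\cdot,\gamma)\|$ is integrable on $U$ for $\cN$-almost every $\gamma$. By Fubini's theorem, the distributional differential of almost every $\gamma$ is therefore $\xi(\cdot,\gamma)$. It is $\C$-linear and $\gamma$ is continuous, so $\gamma$ is holomorphic.

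Let $T$ be the Green current of $f$ on $M\times\Pj^k$. It has continuous potentials and satisfies $f^\star T=d\cdot T$. The mass on a given compact set of the pull-back of $T$ by $\la\mapsto(\la,\gamma(\la))$ is finite, and it is multiplied by $d$ when $\gamma$ is replaced by $\cF(\gamma)$. By recurrence it vanishes for almost every $\gamma$. Over a small ball, let $G$ be the Green function of a lift of $f$ to $\C^{k+1}$. Then $G(\la,\tilde\gamma(\la))$ is pluriharmonic for any lift $\tilde\gamma$ of $\gamma$, and it is zero for a suitable one. For this lift $|\ln\|\tilde\gamma\||\le C$, with $C$ independent of $\gamma$. So $\supp\cN$ is a compact set of holomorphic maps, and they satisfy $\gamma(\la)\in J_\la$. By \cite[Theorem 1.1]{BJX}, the existence of a structural web with such a support implies (A).
\end{proof}

\section{Speed of the preimages of a point}\label{SecSpeed}

We now prove Theorem \ref{ThmWeb}. The statement is local, so we take for $M$ a ball of $\C^m$, and assume that $f$ extends to a neighbourhood of $\overline M$, where it has a homogeneous polynomial lift $F_\la$. The parameter $\la$ ranges in a smaller ball $M'\Subset M$, and all radii are at most a small number $r_*<1$. The positive constants $C,c$ may change from line to line, but they are uniform in $\la$, in the radii and in the numbers of iterations.

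We normalize $dd^c$ so that $\omega=dd^c\log\|z\|$, and also write $\omega$ for its pull-back to $M\times\Pj^k$. The smooth functions $g_n:=d^{-n}\ln\|F_\la^n(z)\|-\ln\|z\|$ satisfy
\[
T_n:=d^{-n}(f^n)^\star\omega=\omega+dd^cg_n,\qquad |g_{n+1}-g_n|\le Cd^{-n}.
\]
We put $\mu_\la^{(n)}:=d^{-kn}(f_\la^n)^\star\omega^k$ and $\mu_\la^{(\infty)}:=\mu_\la$. The index $\la$ is omitted when the parameter is fixed.

\subsection{Large deviations for the rate of contraction}

Let $P\Phi(y):=d^{-k}\sum_{f_\la(z)=y}\Phi(z)$ be the transfer operator. We have
\begin{equation}\label{dual}
\int\Phi\cdot(\Phi'\circ f_\la^n)\,d\mu^{(n+j)}=\int(P^n\Phi)\,\Phi'\,d\mu^{(j)},\qquad \mu^{(n+1)}\le C\mu^{(n)}.
\end{equation}
We write $\|\Phi\|_*\le K$ if $\Phi$ is the difference of two $K\omega$-psh functions on $\Pj^k$. For smooth functions $\|\Phi\|_*\le C\|\Phi\|_{C^2}$. The first assertion below is due to Dinh and Sibony (see \cite{DS}).

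\begin{lem}\label{LemDS}
1) If $\|\Phi\|_*\le K$ and $n\le n'<\infty$, then
\[
\Big\|P^n\Phi-\int\Phi\,d\mu^{(n)}\Big\|_{L^1(\omega^k)}+\Big|\int\Phi\,d\mu^{(n')}-\int\Phi\,d\mu^{(n)}\Big|\le CKd^{-n}.
\]
2) If $\Phi\ge0$, $\|\Phi\|_*\le Cd^j$ and $\int\Phi\,d\mu^{(j)}\le C\eps$ with $\eps\le1$, then $\int\Phi\,d\mu^{(n)}\le C'\eps^c$ for $j\le n<\infty$.
\end{lem}

\begin{proof}
1) Write $dd^c\Phi=S^+-S^-$, where $S^\pm$ are positive closed currents of mass $K$. Then $dd^cP^n\Phi$ is the difference of the currents $d^{-kn}(f_\la^n)_\star S^\pm$, which have mass $Kd^{-n}$. The $\omega$-psh functions of mean zero are bounded in $L^1$, and the mean of $P^n\Phi$ is $\int\Phi\,d\mu^{(n)}$. This bounds the first term. Since $\int\Phi\,d\mu^{(n+1)}=\int P^n\Phi\,d\mu^{(1)}$ and $\mu^{(1)}\le C\omega^k$, the second bound follows for $n'=n+1$, and then in general by summation.

2) By 1) and \eqref{dual}, the integral is at most $C^{i+1}\eps+Cd^{-i}$ for every integer $i\ge0$. Take for $i$ the integer part of a small multiple of $|\ln\eps|$.
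\end{proof}

\begin{lem}\label{LemLD}
For $s>0$ and $1\le j\le n\le\infty$ with $j$ finite, we have
\[
\mu^{(n)}\big\{\|(Df_\la^j)^{-1}\|>d^{-j/4}\big\}\le Ce^{-cj},\qquad \mu^{(n)}\{|\psi|>s\}\le Ce^{-cs}.
\]
\end{lem}

\begin{proof}
Both sets are open, critical points being included, so we may assume that $n$ is finite. Put $N_j:=\|(Df_\la^j)^{-1}\|$. Diagonalizing $(f_\la^j)^\star\omega$ with respect to $\omega$, we find
\[
\int N_j^2\,d\mu^{(j)}=k\,d^{-kj}\int\omega\wedge(f_\la^j)^\star\omega^{k-1}=k\,d^{-j}.
\]
So $\Phi:=\ln^+(e\,d^{j/4}N_j)$ satisfies $\int\Phi\,d\mu^{(j)}\le Cd^{-j/2}$.

The exterior power $\wedge^lDf_\la^j$ is a holomorphic section of $\mathrm{Hom}(\wedge^lT\Pj^k,(f_\la^j)^\star\wedge^lT\Pj^k)$. The curvature of this bundle is bounded by $C(\omega+(f_\la^j)^\star\omega)$. Hence $u_l:=\ln\|\wedge^lDf_\la^j\|+Cd^jg_j$ is $2Cd^j\omega$-psh. As $\ln N_j=u_{k-1}-u_k$, we have $\Phi=\max(u_{k-1}+\mathrm{const},u_k)-u_k$, and so $\|\Phi\|_*\le2Cd^j$. The first estimate follows from assertion 2) of Lemma \ref{LemDS}, because $\Phi\ge1$ on the set in question.

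The function $\psi$ is bounded above and is $C\omega$-psh. So $\Phi:=\max(\psi,1-s)-\psi$ satisfies $\|\Phi\|_*\le C$, and $\Phi\ge1$ on $\{\psi<-s\}$. Since $\mu^{(1)}=d^{-k}e^{2\psi}\omega^k$, we have $\int\Phi\,d\mu^{(1)}\le Ce^{-2s}$. We conclude in the same way.
\end{proof}

We need to control two speeds: that of a moving point, and that of the value of $\psi$ at this point. We gather them in the $\R$-linear map on $\C^m$
\[
\zeta_n(\la,z):=\big(\xi_n,\ D\psi\circ(\mathrm{id},\xi_n)\big),\qquad 1\le n\le\infty,
\]
where $\xi_\infty:=\xi$. By Lemma \ref{LemLD} and the Borel-Cantelli lemma, the series $\xi$ converges $\mu_\la$-almost everywhere.

Let $E_{j,n}$ be the set where $|\psi|>\frac j8\ln d$, or where $\|(Df_\la^i)^{-1}\|>d^{-i/4}$ for some integer $i\in[j,n]$. Outside this set $\|\xi_n-\xi_j\|\le Cd^{-j/4}$, and $\|D\psi\|\le Ce^{-2\psi}\le Cd^{j/4}$ because $e^{2\psi}$ is smooth. Therefore
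\begin{equation}\label{trunc}
\begin{gathered}
\mu^{(n)}(E_{j,n})\le Ce^{-cj},\\
\|\zeta_n-\zeta_j\|\le C,\quad |\psi|\le Cj,\quad |\Jac f_\la^j|\ge1\qquad\text{outside } E_{j,n}.
\end{gathered}
\end{equation}

\subsection{Ramification and the bifurcation current}

Let $z$ be a non-critical point of $f_\la^n$. Its \emph{sheet} of order $n$ is the holomorphic germ $\sigma$ at $\la$ defined by $\sigma(\la)=z$ and $f_{\la'}^n(\sigma(\la'))=f_\la^n(z)$. For $n\ge1$, the differential at $\la$ of $\la'\mapsto(\sigma(\la'),\psi(\la',\sigma(\la')))$ is $\zeta_n(\la,z)$.

We say that $z$ is \emph{$(n,r)$-regular at} $\la$ if its sheet extends holomorphically to $B(\la,r)$, with a graph $\Gamma_\sigma$ avoiding the critical set of $f^n$. Every point is $(0,r)$-regular. The image of an $(n,r)$-regular point is $(n-1,r)$-regular. The largest admissible $r$ is a lower semicontinuous function of $(\la,z)$, so the sets considered below are Borel. The normalization of lifts used in the next lemma is Ueda's \cite{Ue}.

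\begin{lem}\label{LemCauchy}
If $n\ge1$ and $z$ is $(n,r)$-regular at $\la$, then $\|\zeta_n(\la,z)\|\le C(1+|\psi(\la,z)|)/r$.
\end{lem}

\begin{proof}
Lift the sheet to a map $\tilde\sigma:B(\la,r)\to\C^{k+1}\setminus\{0\}$. After dividing it by a $d^n$-th root of a non-vanishing function, $F_{\la'}^n(\tilde\sigma(\la'))$ is a constant unit vector. Then $|\ln\|\tilde\sigma\||\le\sup|g_n|\le C$, and Cauchy's inequality gives $\|D\tilde\sigma(\la)\|\le C/r$.

Now $\psi(\la',\sigma(\la'))$ is the sum of a smooth function of $(\la',\tilde\sigma(\la'))$ and of $\ln|\det DF_{\la'}(\tilde\sigma(\la'))|$. The latter function is pluriharmonic and bounded above by $C$. By Harnack's inequality, its gradient at $\la$ is at most $C(1+|\psi(\la,z)|)/r$.
\end{proof}

Let $C_f$ be the critical divisor of $f$ and $\pi:M\times\Pj^k\to M$ the projection. The ramification of the sheets is measured by the currents $\nu_n:=\pi_\star(T_n^k\wedge[C_f])$. We use the formula of Bassanelli and Berteloot \cite{BaBe}:
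\[
dd^cL=\pi_\star(T^k\wedge[C_f]),\qquad T:=\omega+dd^c\lim_ng_n.
\]
It shows that $\nu_n\to dd^cL$. Moreover $\nu_{n+1}-\nu_n=dd^cl_n$, where
\[
l_n(\la):=\sum_{i=0}^{k-1}\int_{\{\la\}\times\Pj^k}(g_{n+1}-g_n)\,T_{n+1}^i\wedge T_n^{k-1-i}\wedge[C_{f_\la}].
\]
The critical divisor $C_{f_\la}$ has constant degree and varies continuously, so $l_n$ is continuous and $|l_n|\le Cd^{-n}$. Thus $L_n:=L-\sum_{i\ge n}l_i$ is continuous and satisfies
\[
dd^cL_n=\nu_n,\qquad |L_n-L|\le Cd^{-n}.
\]

Let $\delta(\la,r)$ be the mean of $L-L(\la)$ on the sphere $\partial B(\la,r)$, and define $\delta_n(\la,r)$ in the same way from $L_n$. The Lelong-Jensen formula gives, for a constant $c_m>0$,
\begin{equation}\label{Jensen}
\delta(\la,r)=c_m\int_0^r\Theta(\la,s)\,\frac{ds}s,\qquad \int_{B(\la,r)}\nu_n\wedge\beta^{m-1}\le Cr^{2m-2}\delta_n(\la,2r).
\end{equation}
The sequence $(L_n)$ is equicontinuous. So there is a non-decreasing function $\epsilon(r)$, tending to $0$ with $r$, such that
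\begin{equation}\label{deltan}
\delta_n(\la,r)\le\min\big\{\epsilon(r),\ \delta(\la,r)+Cd^{-n}\big\}.
\end{equation}

We now count the sheets which are lost at each pull-back. This kind of count is classical in the construction of inverse branches; see \cite{BD2,DS}, and \cite{BeBr} for stable families.

\begin{lem}\label{LemCount}
For $n\ge1$ and $r<r'$, let $X_n(\la,r,r')$ be the set of $(n-1,r')$-regular points at $\la$ having a preimage under $f_\la$ which is not $(n,r)$-regular. Then
\[
\mu_\la^{(n-1)}\big(X_n(\la,r,r')\big)\le C\,(1-r/r')^{2-2m}\,\delta_n(\la,2r').
\]
When $m=1$, the bound $C\delta_n(\la,2r')$ also holds for $r=r'$.
\end{lem}

\begin{proof}
Let $y$ be a regular value of $f_\la^n$ and set
\[
Z_y:=\{(\la',z)\in C_f\;\colon\;\la'\in B(\la,r'),\ f_{\la'}^n(z)=y\}.
\]
Consider a point $x\in X_n(\la,r,r')$ with $f_\la^{n-1}(x)=y$, and let $\sigma$ be its sheet of order $n-1$ on $B(\la,r')$. The analytic set $Z_\sigma:=C_f\cap f^{-1}(\Gamma_\sigma)$ is contained in $Z_y$. It is locally defined by $k+1$ equations, so its dimension is everywhere at least $m-1$. The map $\pi$ is proper and finite on $Z_\sigma$, and $\la\notin\pi(Z_\sigma)$.

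The set $\pi(Z_\sigma)$ meets $B(\la,r)$. Otherwise $f^{-1}(\Gamma_\sigma)$ would be an unramified covering of this ball, and all preimages of $x$ would be $(n,r)$-regular. So $\pi(Z_\sigma)$ is a hypersurface of $B(\la,r')$ which meets $B(\la,r)$. Lelong's inequality gives
\[
\int_{Z_\sigma}\pi^\star\beta^{m-1}\ge c\,(r'-r)^{2m-2}.
\]
When $m=1$, this just says that $Z_\sigma$ has at least one point, which remains true for $r=r'$.

By uniqueness of lifts, distinct points $x$ give disjoint sets $Z_\sigma$. Their number is therefore at most $C(r'-r)^{2-2m}\int_{Z_y}\pi^\star\beta^{m-1}$. The measure to be estimated is $d^{-k(n-1)}$ times the mean of this number with respect to $\omega^k(y)$. By the coarea formula on $C_f$,
\[
\int\Big(\int_{Z_y}\pi^\star\beta^{m-1}\Big)\,\omega^k(y)\le d^{kn}\int_{B(\la,r')}\nu_n\wedge\beta^{m-1}.
\]
We conclude by \eqref{Jensen}.
\end{proof}

\subsection{Estimate of the speed}

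The first pull-backs ramify even in a stable family, so their contribution cannot be bounded in terms of $dd^cL$. We get around this by keeping only the sheets which survive the first $j$ steps, and using the fact that their further preimages equidistribute.

\begin{prop}\label{PropSpeed}
If $r_*$ is small enough, there exist an integer $A\ge1$ and a constant $C_0$ such that, for all $\la\in M'$, $r\le r_*$, $j\ge1$ and $Aj\le n\le\infty$,
\[
\mu_\la^{(n)}\big\{\|\zeta_n\|>C_0\,j/r\big\}\le Cj\,\delta(\la,2r)+Ce^{-cj}.
\]
\end{prop}

\begin{proof}
Assume first that $m=1$. Write $\delta:=\delta(\la,2r)$. We may suppose that $j\delta$ is less than a small constant, since otherwise there is nothing to prove.

Let $G_i$ be the set of $(i,r)$-regular points at $\la$. We have $G_i\subset f_\la^{-1}(G_{i-1})$ and $(f_\la)_\star\mu^{(i)}=\mu^{(i-1)}$. Lemma \ref{LemCount} and \eqref{deltan} give
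\begin{equation}\label{loss}
0\le\mu^{(i-1)}(G_{i-1})-\mu^{(i)}(G_i)\le C\delta+C\min\{\epsilon(2r),d^{-i}\}.
\end{equation}
The sum over $i$ of the last term tends to $0$ with $r$. Hence $\mu^{(j)}(G_j)\ge1/2$ if $r_*$ is small.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $]-\infty,1/2]$ and to $1$ on $[1,+\infty[$. Let $H:=C_0j/2r$, with $C_0$ large, and define
\[
\Phi:=\chi\big(\|\zeta_j\|/H\big)\,\chi\big(|\Jac f_\la^j|\big).
\]
The derivatives of $f^j$ of order at most $3$ are bounded by $e^{Cj}$. On the support of $\Phi$ we have $|\Jac f_\la^j|\ge1/2$, so $\|(Df_\la^j)^{-1}\|$ and $e^{-\psi}$ are also bounded by $e^{Cj}$ there. Thus $\Phi$ is smooth on $\Pj^k$ and $\|\Phi\|_*\le C\|\Phi\|_{C^2}\le e^{Cj}$.

Put $\ell:=Aj$ and $N:=\ell+j$. By Lemma \ref{LemDS} and the bound $\mu^{(j)}\le C^j\omega^k$, we can fix $A$ so large that
\begin{equation}\label{mix}
\Big\|P^\ell\Phi-\int\Phi\,d\mu^{(\ell)}\Big\|_{L^1(\mu^{(j)})}+\Big|\int\Phi\,d\mu^{(n)}-\int\Phi\,d\mu^{(\ell)}\Big|\le Ce^{-j}
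\end{equation}
for all $n\ge\ell$. This includes $n=\infty$, as $\Phi$ is continuous.

On $G_N\setminus E_{j,N}$, Lemma \ref{LemCauchy} and \eqref{trunc} give $\|\zeta_j\|\le Cj/r$. So $\Phi$ vanishes there if $C_0$ is large. Summing \eqref{loss} over $j<i\le N$, we see that $f_\la^{-\ell}(G_j)\setminus G_N$ has $\mu^{(N)}$-measure at most $Cj\delta+Cd^{-j}$. Therefore, by \eqref{dual},
\[
\int_{G_j}P^\ell\Phi\,d\mu^{(j)}=\int_{f_\la^{-\ell}(G_j)}\Phi\,d\mu^{(N)}\le Cj\delta+Ce^{-cj}.
\]
Since $\mu^{(j)}(G_j)\ge1/2$, it follows from \eqref{mix} that $\int\Phi\,d\mu^{(n)}\le Cj\delta+Ce^{-cj}$ for all $n\ge\ell$. Finally, \eqref{trunc} shows that $\Phi=1$ on $\{\|\zeta_n\|>2H\}\setminus E_{j,n}$. This proves the proposition for $m=1$.

For $m>1$, apply this to the restriction of $f$ to the line $\la+\C e$, where $e$ is a unit vector. The objects $L$, $L_n$ and $\zeta_n$ of the restricted family are the restrictions of those of $f$, so all constants are uniform in $(\la,e)$. We obtain the estimate for the set $\{\|\zeta_n(e)\|>C_0j/r\}$, with $\delta$ computed on this line. The mean over $e$ of this last quantity is $\delta(\la,2r)$. On the other hand, every $\R$-linear map $\zeta$ on $\C^m$ satisfies $\|\zeta(e)\|\ge c\|\zeta\|$ on at least half of the unit sphere. It remains to integrate in $e$ and to increase $C_0$.
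\end{proof}

Assertion 2) of Theorem \ref{ThmWeb} follows at once. By \eqref{Jensen} we have $\int_{M'}\delta(\la,2r)\,d\la\le Cr^2$. Take $n=\infty$, $r=2^{-i}$, and for $j$ a fixed large multiple of $i$. We get
\[
\int_{M'}\mu_\la\{\|\xi\|>Ci2^i\}\,d\la\le Ci\,4^{-i}
\]
for all large $i$, which implies the integrability of $\|\xi\|$.

\subsection{Construction of the local web}

We finally prove assertion 1) of Theorem \ref{ThmWeb}. Constants may now depend on $\phi$. By \eqref{tame} and \eqref{Jensen}, the point $t_0$ has a cube neighbourhood $U_0$, with $\phi(U_0)\subset M'$, such that for small $r$
\begin{equation}\label{tame2}
\int_{U_0}\delta(\phi(t),r)\,dt\le Cr^q|\ln r|^{-a},\qquad a>2q+1.
\end{equation}
Fix an integer $b$ with $e^{-cb}\le2^{-q-1}$, where $c$ is valid in both Lemma \ref{LemLD} and Proposition \ref{PropSpeed}. Then fix $\theta\in\,]0,1[$ such that
\[
\theta^qd>1\qquad\text{and}\qquad\theta^{Ab}\ge1/2.
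\]
Let $U\subset U_0$ be a cube neighbourhood of $t_0$ of small side $r_0$, and put $r_n:=r_0\theta^n$.

\medskip
\emph{Step 1: half of the sheets survive over $U$.} Let $\cS_0\subset\cC(U)$ be the set of constant maps. Let $\cS_n$ be the set of $\gamma\in\cF^{-1}(\cS_{n-1})$ such that $\gamma(t)$ is $(n,r_n)$-regular at $\phi(t)$ for every $t\in U$. By uniqueness of lifts, distinct elements of $\cS_n$ have disjoint graphs. For the same reason, if $\gamma\in\cS_n$ and $\sigma$ is the sheet of $\gamma(t)$, then $\gamma=\sigma\circ\phi$ on every connected set which contains $t$ and is mapped by $\phi$ into $B(\phi(t),r_n)$. We define a measure $\cM_n$ on $\cC(U)$ by
\[
\cM_n(\mathcal E):=d^{-kn}\int\#\{\gamma\in\mathcal E\cap\cS_n\;\colon\;\gamma_n\equiv y\}\;\omega^k(y).
\]
It satisfies $p_{t\star}\cM_n\le\mu_{\phi(t)}^{(n)}$ and $\cF_\star\cM_n\le\cM_{n-1}$. Its mass $\|\cM_n\|$ equals $1$ for $n=0$.

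We estimate the loss of mass at step $n$. Put $r:=(r_{n-1}+r_n)/2$. Cut $U$ into congruent cubes of side comparable to $r_n$, whose images under $\phi$ have diameter less than $r-r_n$. There are at most $C\theta^{-qn}$ of them. In each one, choose a point $t'$ minimizing $\delta_n(\phi(\cdot),2r_{n-1})$.

Suppose that $\gamma\in\cS_{n-1}$ satisfies $\gamma(t')\notin X_n(\phi(t'),r,r_{n-1})$ for every $t'$. Then the $d^k$ preimages of $\gamma(t')$ have disjoint sheets over $B(\phi(t'),r)$. For $t$ in the cube of $t'$, this ball contains $B(\phi(t),r_n)$, and the values of these sheets at $\phi(t)$ are the preimages of $\gamma(t)$. So for every $t\in U$ all preimages of $\gamma(t)$ are $(n,r_n)$-regular, and in particular are not critical. As $U$ is simply connected, $\gamma$ has $d^k$ preimages in $\cS_n$. By Lemma \ref{LemCount}, \eqref{deltan} and \eqref{tame2}, we obtain
\[
\|\cM_{n-1}\|-\|\cM_n\|\le C\sum_{t'}\delta_n(\phi(t'),2r_{n-1})\le C\min\big\{\theta^{-qn}\epsilon(2r_0),\ n^{-a}+(\theta^qd)^{-n}\big\},
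\]
with $C$ independent of $r_0$. By dominated convergence, the sum over $n$ of the right-hand side tends to $0$ with $r_0$. We fix $r_0$ so small that $\|\cM_n\|\ge1/2$ for all $n$.

\medskip
\emph{Step 2: a modulus of continuity.} Let $n\ge1$. We consider the integers $i\ge i_0$, where $i_0$ is fixed and large, and put $H_i:=C_1i2^i$ with $C_1$ large. For $\gamma\in\cS_n$, let $w_i(\gamma)$ be the Lebesgue measure of $\{t\in U:\|\zeta_n(\phi(t),\gamma(t))\|>H_i\}$. We claim that, uniformly in $n$,
\begin{equation}\label{wi}
\int w_i\,d\cM_n\le C\,2^{-qi}\,i^{1-a}.
\end{equation}
If $n\ge Abi$, this follows from Fubini's theorem, \eqref{tame2} and Proposition \ref{PropSpeed} with $j=bi$ and $r=2^{-i}$. If $n<Abi$, then $r_n\ge r_02^{-i}$. By Lemma \ref{LemCauchy}, the inequality $\|\zeta_n\|>H_i$ then forces $|\psi|>bi$, and Lemma \ref{LemLD} bounds the integral by $C2^{-(q+1)i}$. This proves the claim.

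Since $a>2q+1$, there is $\eps>0$ with $2+\eps<(a-1)/q$. Set
\[
S_n(\gamma):=\sum_{i\ge i_0}i^\eps\,H_{i+1}\,w_i(\gamma)^{1/q}.
\]
By \eqref{wi} and H\"older's inequality,
\begin{equation}\label{Sn}
\int S_n\,d\cM_n\le C\sum_ii^{\,1+\eps+(1-a)/q}\le C.
\end{equation}

For $\gamma\in\cS_n$, the map $Y:=(\gamma,\psi(\phi,\gamma))$ is Lipschitz, because $\gamma$ is locally a sheet composed with $\phi$. For every $I\ge i_0$ we have, almost everywhere,
\[
\|DY\|\le C\|\zeta_n(\phi,\gamma)\|\le CH_I+C\sum_{i\ge I}H_{i+1}\mathbf 1_{\{\|\zeta_n\|>H_i\}}.
\]
On a cube $U'\subset U$, the oscillation of $Y$ is at most $C\sup_{t\in U'}\int_{U'}\|DY(s)\|\,|s-t|^{1-q}ds$. Moreover $\int_E|s-t|^{1-q}ds\le C|E|^{1/q}$ for every measurable set $E$. For these two facts see \cite[Lemmas 7.16 and 7.12]{GT}. Hence, for every cube $U'\subset U$ of side $h$ and every measurable $E\subset U$,
\begin{equation}\label{modulus}
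\osc_{U'}Y\le C\big(H_Ih+I^{-\eps}S_n(\gamma)\big),\qquad\int_E\|DY\|\le C\big(H_I|E|+I^{-\eps}S_n(\gamma)\big).
\end{equation}

\medskip
\emph{Step 3: passing to the limit.} For $K>0$, let $\cK_K$ be the closure in $\cC(U)$ of
\[
\bigcup_{n\ge1}\{\gamma\in\cS_n\;\colon\;S_n(\gamma)\le K\}.
\]
By \eqref{modulus}, the maps in this union are equicontinuous and have uniformly integrable derivatives. So $\cK_K$ is compact and is contained in $W^{1,1}(U)$. By \eqref{Sn}, its complement has $\cM_n$-measure at most $C/K$ for every $n\ge1$. The first inequality of \eqref{modulus} also gives $\Psi(\gamma)\le|\psi(\phi(t_0),\gamma(t_0))|+C+CS_n(\gamma)$. Hence $\int\Psi\,d\cM_n\le C$, by Lemma \ref{LemLD} and \eqref{Sn}.

As in \cite{BBD}, we take Ces\`aro means. By Prokhorov's theorem, the measures $\frac1N\sum_{n=1}^N\cM_n$ converge weakly along a subsequence to a measure of mass at least $1/2$. Let $\cM$ be its normalization. It is carried by $\bigcup_K\cK_K\subset W^{1,1}(U)$. It integrates $\Psi$, because $\Psi$ is lower semicontinuous. It is $\cF$-invariant, because the positive measures $\cM_{n-1}-\cF_\star\cM_n$ have summable masses. Finally, for every $t\in U$, the measure $p_{t\star}\cM$ is an $f_t$-invariant probability measure bounded by $2\mu_t$. It equals $\mu_t$ by ergodicity. So $\cM$ is a structural web over $U$, and Theorem \ref{ThmWeb} is proved. \qed

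\end{document}
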